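\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,microtype}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\II}{\mathrm{II}_1}
\title[Indices of commuting square subfactors]
{Almost all admissible numbers are indices\\ of commuting square subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\raggedbottom

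\begin{abstract}
The Jones index of a subfactor built from a commuting square of
finite-dimensional algebras is a totally positive algebraic integer which
exceeds its other conjugates. We prove that in any given totally real
number field $K$ there is asymptotically no further restriction. For each
$\varepsilon>0$, all but finitely many totally positive integers $\lambda$
of $K$ whose images under the other embeddings are at most
$(1-\varepsilon)\lambda$ are indices of irreducible commuting square
subfactors with Temperley--Lieb--Jones standard invariant. The necessary
condition is thus sufficient on a set of density one in every field.

The commuting squares are assembled from orthogonal designs, finite covers
and a Kochen--Specker configuration. As an application, for $K\ne\Q$ we
realize every set of rational projection traces allowed by a theorem of
Bisch and Nicoar\u a at an index which generates $K$.
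\end{abstract}
\maketitle

\section{Introduction}

Many irreducible subfactors of the hyperfinite $\II$ factor are obtained by
solving a finite system of matrix equations, Popa's commuting square
condition \cite{P83}. The solutions found so far are tied to particular
graphs or groups, and it is an old problem to decide which Jones indices
\cite{J} this method can reach (see \cite{GHJ}, \cite{Schou},
\cite[\S6]{P23}). We begin with the construction.

Consider unital inclusions of finite-dimensional $C^*$-algebras
\begin{equation}\label{eq:square}
 \begin{array}{ccc}
 A_{1,0}&\subset&A_{1,1}\\
 \cup&&\cup\\[-2pt]
 A_{0,0}&\subset&A_{0,1}
 \end{array}
\end{equation}
with a faithful trace on $A_{1,1}$. They form a \emph{commuting square} if
$E_{A_{1,0}}E_{A_{0,1}}=E_{A_{0,0}}$. We always require that
$A_{1,0}A_{0,1}$ span $A_{1,1}$, that the four inclusion graphs be
connected, and that the trace be a Markov trace for all four inclusions.
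The basic construction extends \eqref{eq:square} to a grid $(A_{i,j})$. The
limits of its first two columns form a hyperfinite subfactor $N\subset M$,
called a \emph{commuting square subfactor}. Its index is $\|X\|^2$, where
$X$ is the inclusion matrix of $A_{0,0}\subset A_{0,1}$.

The conjugates of $\|X\|^2$ are eigenvalues of $XX\tp$. The index is
therefore an algebraic integer $\lambda$ all of whose conjugates lie in
$(0,\lambda]$. We call such a number \emph{admissible}. Let $\mathcal I$ be
the set of indices greater than four of commuting square subfactors whose
higher relative commutants are generated by the Jones projections. These
subfactors are irreducible, with principal graph $A_\infty$ and
Temperley--Lieb--Jones standard invariant.

\begin{theorem}\label{th:main}
Let $K\subset\R$ be a totally real number field with ring of integers
$\OK$, and let $0<\varepsilon<1$. Then $\mathcal I$ contains all but
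finitely many of the positive $\lambda\in\OK$ which satisfy
\[
 0<\sigma(\lambda)\le(1-\varepsilon)\lambda
 \qquad\text{for every embedding }\sigma:K\to\R,\ \sigma\ne\mathrm{id}.
\]
\end{theorem}

We sketch the proof. A commuting square is given by a biunitary connection,
that is, an array of numbers which forms unitary matrices when it is
arranged in either of two ways. We first separate the two arrangements. We
construct two families of orthogonal designs whose nonzero entries agree as
labeled multisets. The entries are signed square roots of finitely many
numbers, obtained by Diophantine approximation of the Perron--Frobenius
weights. After passing to finite covers, the two families can be fitted
together into a connection on some multiple $jY$ of any given graph $Y$.

This alone would give only indices divisible by a large square. A
Kochen--Specker configuration turns a connection on $jY$ into one on $kY$
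with $k\equiv1\pmod j$. Connections with the same vertical graphs can be
added, so we obtain connections on all large graphs in a cone with fixed
Perron--Frobenius vectors. Using the units of $K$, we write $\lambda$ as
the squared norm of a union of such graphs. A maximum principle and
Ocneanu compactness then compute the standard invariant.

\begin{corollary}\label{cor:density}
Let $K\subset\R$ be a totally real number field.
\begin{enumerate}
\item[\textup{(i)}] Among the admissible $\lambda\in\OK$ with $\lambda\le x$,
the proportion lying in $\mathcal I$ tends to one as $x\to\infty$.
\item[\textup{(ii)}] All but finitely many totally positive Pisot numbers
which generate $K$ lie in $\mathcal I$.
\item[\textup{(iii)}] If $\lambda>1$ is admissible, then $m\lambda$ and
$\lambda^m$ lie in $\mathcal I$ for all large integers $m$.
\end{enumerate}
\end{corollary}

In particular the index of an irreducible commuting square subfactor is
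subject to no congruence condition, and to no condition on its field beyond
total reality. At finite depth, by contrast, the index is cyclotomic
\cite{ENO}.

Bisch and Nicoar\u a proved that the projection traces in the higher
relative commutants of a commuting square subfactor generate the field of
the index. They also proved that the rational ones form the set
$[0,1]\cap\Z[1/b]$, where $b$ is the gcd of the nonleading coefficients of
the minimal polynomial of the index \cite[Lemma~3.1 and Theorem~3.2]{BN}.
Related restrictions were found by Nicoar\u a and Popa \cite{NP}. The next
result is a converse.

\begin{corollary}\label{cor:traces}
Let $K\ne\Q$ be a totally real subfield of $\R$ of finite degree, and let
$b\ge1$ be an integer. There is an irreducible commuting square subfactor
whose projection traces generate $K$ and whose rational projection traces
form the set $[0,1]\cap\Z[1/b]$. For $b=1$ its index can be taken to be a
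unit.
\end{corollary}

The closest earlier existence results solve the connection equations on
specific graphs. They include the stars of Haagerup and Schou and Ocneanu's
example on $E_{10}$ \cite{Schou}, and the families with which Bisch and
C\'aceres obtain $A_\infty$ subfactors of small index \cite{BC}.
Nicoar\u a produced Temperley--Lieb--Jones examples of integer index by
intersecting standard invariants \cite{N}, and we use direct sums of
connections in the same way. We also rely on a topological generation
theorem of Chirvasitu \cite{Ch}, in the line of \cite{BCV}. The
combinatorial tools are credited where they appear.

Our exceptional set depends on $K$ and $\varepsilon$, and we give no
estimate for it. We do not decide whether every squared norm of a finite
graph is the index of an irreducible commuting square subfactor, and the
method gives no information near index four.

In Section~\ref{sec:conn} we construct a connection on a multiple of an
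arbitrary graph. In Section~\ref{sec:div} we remove the divisibility
condition. Section~\ref{sec:comm} computes the higher relative commutants.
In Section~\ref{sec:norm} we construct graphs of prescribed norm and prove
the results stated above.

\medskip
\noindent\textbf{AI Statement.} The arguments and the text of this paper
were produced by an AI system.

\section{Connections on multiples of a graph}\label{sec:conn}

A \emph{graph} is a finite bipartite graph. We identify it with a
nonnegative integer matrix $X$, whose rows are indexed by the even vertices
$V$ and whose columns are indexed by the odd vertices $V'$. Throughout,
$a,c\in V$ and $b,d\in V'$. The set of edges from $a$ to $b$ is $E_{ab}$,
and the letters $e$ and $f$ denote edges in $E_{ab}$ and $E_{cd}$,
respectively. \emph{Perron vectors} of $X$ are positive vectors $\mu,\nu$
with $X\nu\in\R\mu$ and $X\tp\mu\in\R\nu$.

A \emph{connection} on $X$ consists of finite-dimensional Hilbert spaces
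$H_{ac}$, $H'_{bd}$ and operators $u_{ef}:H'_{bd}\to H_{ac}$ with the
following properties.
\begin{enumerate}
\item[(C1)] For each $(a,d)$, the block matrix $(u_{ef})$, with rows indexed
by the edges $f$ ending at $d$ and columns by the edges $e$ starting at
$a$, is $\sqrt{\mu_a\nu_d}$ times a unitary.
\item[(C2)] For each $(b,c)$, the block matrix $(u_{ef})$, with rows indexed
by the edges $e$ ending at $b$ and columns by the edges $f$ starting at
$c$, is $\sqrt{\nu_b\mu_c}$ times a unitary.
\end{enumerate}
Rescaling $\nu$ only rescales $u$. The \emph{dimension} of the connection
is the pair of matrices $h=(\dim H_{ac})$ and $h'=(\dim H'_{bd})$, and $h$
is its \emph{left dimension}. Conditions (C1) and (C2) are Ocneanu's
biunitarity. If $X$, $h$ and $h'$ are connected as bipartite graphs, the
connection defines a commuting square \eqref{eq:square} with
$A_{0,0}=\C^V$, horizontal graphs $X$ and vertical graphs $h,h'$
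\cite[Ch.~5]{JS}, \cite[Ch.~11]{EK}.

We use four operations. Connections on $X$ have a \emph{direct sum}, in
which the Hilbert spaces are added. A connection can be \emph{amplified} by
tensoring with an identity operator. Connections of equal dimension on
graphs $X_1,X_2$ with the same Perron vectors have an \emph{edge sum},
which is a connection on $X_1+X_2$. Finally, suppose $X_1,X_2$ have the same
$(V,\mu)$ and disjoint odd vertex sets. Connections on them with equal left
dimension have a \emph{concatenation}, which is a connection on the
juxtaposed matrix $(X_1|X_2)$. In the last two operations $u_{ef}=0$ when
$e$ and $f$ come from different graphs.

For the rest of this section $Y$ is a connected graph, with $Y\nu=\delta\mu$
and $Y\tp\mu=\delta\nu$. A \emph{panel of the first kind} at $(a,d)$ is a
real square matrix $P$ with $PP\tp=\mu_a\nu_dI$, whose rows are labeled by
edges $f$ ending at $d$ and whose columns are labeled by edges $e$ starting
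at $a$. A \emph{panel of the second kind} at $(b,c)$ has
$PP\tp=\nu_b\mu_cI$, rows labeled by edges $e$ ending at $b$, and columns
labeled by edges $f$ starting at $c$. Labels may be repeated.

An \emph{entry} will mean a nonzero entry. Its \emph{type} is $(e,f,z)$,
where $z$ is its value. Rows and columns are called \emph{lines}. A row
determines a pair $(a,c)$ and a column determines a pair $(b,d)$. The
\emph{type} of a line consists of its kind, this pair and its label. A
finite family of panels with positive weights is \emph{balanced}, with
parameters $(h,h')$, if the following hold.
\begin{enumerate}
\item[(B1)] The entries of each type have the same total weight in the
panels of the first kind as in those of the second kind.
\item[(B2)] Every possible type of row over $(a,c)$ has total weight
$h_{ac}$, and every possible type of column over $(b,d)$ has total weight
$h'_{bd}$.
\item[(B3)] Every pair $(e,f)$ occurs in the type of some entry.
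\end{enumerate}

\begin{lemma}\label{lem:balanced}
There is a balanced family with parameters $(\mu\mu\tp,\nu\nu\tp)$.
\end{lemma}

\begin{proof}
Let $L$ be the space of real $V\times V'$ matrices $s$ with $sY\tp=Ys\tp$
and $s\tp Y=Y\tp s$. It is defined over $\Q$ and contains $w=\mu\nu\tp$.
For $s\in L$, the pair $(s\nu,s\tp\mu)$ satisfies the same eigenvalue
equations as $(\mu,\nu)$, so it is a multiple of $(\mu,\nu)$. We first find
a function $p_s$ on pairs of edges, linear in $s\in L$, such that
\begin{equation}\label{eq:marg}
\begin{aligned}
 \sum_{e\text{ from }a}p_s(e,f)&=s_{ad}\,\mu_a\mu_c,&\qquad
 \sum_{f\text{ to }d}p_s(e,f)&=s_{ad}\,\nu_b\nu_d,\\
 \sum_{e\text{ to }b}p_s(e,f)&=s_{cb}\,\nu_b\nu_d,&
 \sum_{f\text{ from }c}p_s(e,f)&=s_{cb}\,\mu_a\mu_c.
\end{aligned}
\end{equation}
Let $\partial$ send a function on the edges to its sums at the vertices.
As $Y$ is connected, the range of $\partial$ consists of the functions with
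equal totals over $V$ and $V'$. The system has the form
$(\partial\otimes1)p=F$, $(1\otimes\partial)p=G$. Because $(s\nu,s\tp\mu)$
is a multiple of $(\mu,\nu)$, the functions $F(\cdot,f)$ and $G(e,\cdot)$
lie in the range of $\partial$. Moreover
$(1\otimes\partial)F=(\partial\otimes1)G$. At $(a,c)$ and $(b,d)$ this is
the definition of $L$, and at $(a,d)$ and $(b,c)$ it follows from the
eigenvalue equations. If $\partial^-$ is a right inverse of $\partial$ on
its range, a solution is therefore
\[
 (\partial^-\otimes1)F+(1\otimes\partial^-)G
 -(\partial^-\otimes\partial^-)(1\otimes\partial)F .
\]
For $s=w$, the function $\mu_a\nu_b\mu_c\nu_d/\delta$ is also a solution.
After adding a linear functional of $s$ times a solution of the homogeneous
system, we may assume that this function is $p_w$.

Let $L_0\subset L$ be the smallest rational subspace containing $w$, and
put $r=\dim L_0+1$. By Kronecker's theorem, for every $t_0$ the vectors
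$s-tw$, with $s\in L_0$ integral and $t\ge t_0$, are dense in $L_0$. Given
$\eta>0$, choose $r$ of them, $s^i-t_iw$, which have norm less than $\eta$
and have $0$ as a convex combination with positive coefficients. Then
\begin{equation}\label{eq:atoms}
 \mu_a\nu_d=\sum_{i=1}^ry_i\,s^i_{ad}\qquad\text{for some }y_i>0 .
\end{equation}
With $t_0$ large, all $s^i_{ad}$ and all values of $p_{s^i}$ are positive.

Fix $(a,d)$. Let $\Sigma$ be the disjoint union of sets $\Sigma_i$ of sizes
$s^i_{ad}$. On $(\R^2)^{\otimes\Sigma}$ take the Jordan--Wigner matrices
$\gamma_\tau$, $\tau\in\Sigma$. They are anticommuting symmetric signed
permutation matrices, and $\gamma_\tau$ joins the row $g\in\{0,1\}^\Sigma$
to the column $g^\tau$ obtained by changing the coordinate $\tau$. By
\eqref{eq:atoms}, the matrix
\[
 P=\sum_i\sqrt{y_i}\sum_{\tau\in\Sigma_i}\gamma_\tau
\]
satisfies $PP\tp=\mu_a\nu_dI$. It is an orthogonal design in the sense of
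\cite{GS}. We label it at random. Put
\[
 \alpha(f)=\frac{\mu_c}{\delta\nu_d},\qquad
 \beta(e)=\frac{\nu_b}{\delta\mu_a},\qquad
 q_i(e,f)=\frac{p_{s^i}(e,f)}{\delta\mu_a\nu_d}-s^i_{ad}\,\alpha(f)\beta(e).
\]
Here $\alpha$ and $\beta$ are probability distributions on the possible row
and column labels. Both marginals of $q_i$ vanish, by the first line of
\eqref{eq:marg}. The expression defining $q_i$ is linear in $s^i$ and
vanishes at $w$, so $q_i=O(\eta)$. Since $r$ does not depend on $\eta$, for
small $\eta$ each $\alpha\beta+rq_i$ is a probability distribution with
marginals $\alpha$ and $\beta$.

Choose $i$ uniformly in $\{1,\dots,r\}$, and take an element
$\tau\in\Sigma_i$. Label the pairs (row $g$, column $g^\tau$) independently
with the law $\alpha\beta+rq_i$, and multiply $P$ by a random sign. An entry
in any other direction joins a row and a column from different pairs, so
its labels are independent. The expected number, per row, of entries from
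$\Sigma_i$ with labels $(e,f)$ is thus $s^i_{ad}\alpha\beta+q_i$.

Weight the finitely many labeled panels in proportion to their
probabilities, so that the rows have total weight $\delta\mu_a\nu_d$. The
rows labeled $f$ then have weight $\mu_a\mu_c$, and the columns labeled $e$
have weight $\nu_b\nu_d$. For each $i$ and each sign, the entries
$\pm\sqrt{y_i}$ from $\Sigma_i$ with labels $(e,f)$ have weight
$p_{s^i}(e,f)/2$.

For panels of the second kind at $(b,c)$, use $s^i_{cb}$ in place of
$s^i_{ad}$, the label distributions $\mu_a/(\delta\nu_b)$ and
$\nu_d/(\delta\mu_c)$, and the second line of \eqref{eq:marg}. This gives
the same weights of lines and entries.
\end{proof}

A connection is \emph{uniform} if all its Hilbert spaces are nonzero and,
whenever $E_{ab}$ and $E_{cd}$ are nonempty, the operators
\begin{equation}\label{eq:uniform}
 \sum_{e\in E_{ab},\,f\in E_{cd}}u_{ef}u_{ef}^*,\qquad
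 \sum_{e\in E_{ab},\,f\in E_{cd}}u_{ef}^*u_{ef}
\end{equation}
are positive multiples of the identity.

\begin{lemma}\label{lem:assemble}
Suppose there is a balanced family with integer weights and parameters
$(h,h')$. Then for some positive integers $j$ and $\kappa$ the graph $jY$
has a uniform connection of dimension $(\kappa h,\kappa h')$.
\end{lemma}

\begin{proof}
Repeat each panel according to its weight. By (B1) we can identify the
entries of the first kind with those of the second kind, preserving types.
Each entry then lies on four lines. We form four auxiliary graphs, in each
of which the edges are the entries. The vertices of the \emph{left} graph
are the rows of both kinds, and those of the \emph{right} graph are the
columns of both kinds. The vertices of the \emph{top} graph are the columns
of the first kind and the rows of the second kind. The remaining lines are
the vertices of the \emph{bottom} graph.

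The pair $(a,c)$ is constant on a left component, $(b,d)$ on a right
component, $e$ on a top component and $f$ on a bottom component. Together
with the side, this is the \emph{type} of the component. Left and right
components are called \emph{vertical} and the others \emph{horizontal}.
Every line belongs to one vertical and one horizontal component. We say
that the family is \emph{separated} if no two lines belong to the same two
components.

We first make the family separated by passing twice to a mod two homology
cover. Covers of this sort are used for a similar purpose in \cite{Otto}.
Let $\mathcal S$ be the set of entries, and let $G$ be the group of subsets
of $\mathcal S$ under symmetric difference. The cover has entry set
$\mathcal S\times G$ and one copy $(P,g)$ of each panel for each $g\in G$.
The entries of $(P,g)$ are the $(s,g)$, $s\in P$, for the first kind and
the $(s,g+\{s\})$, $s\in P$, for the second kind. The cover is balanced,
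with parameters multiplied by $|G|$. Suppose the lines $(\ell,g)$ and
$(\ell',g')$ lie in one component of one of the four graphs. A path between
them projects to a walk from $\ell$ to $\ell'$, and $g+g'$ is the set of
entries which this walk uses an odd number of times. Thus $g+g'$ lies in
the component of $\ell$, and its mod two boundary is $\ell+\ell'$.

Taking $g=g'$, we see that in the first cover two distinct rows, or two
distinct columns, of one panel never lie in a common component. Now cover
again, and suppose that two rows $(\ell,g)$, $(\ell',g')$ of the first kind
share both their left and their bottom component. The left walk shows that
$g+g'$ meets each row of the second kind in an even number of entries. The
bottom walk shows that $g+g'$ lies in one bottom component. Distinct
entries of a row of the second kind lie in distinct columns of one panel,
hence in distinct bottom components. So $g+g'$ is empty, and the two rows
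coincide. The other three cases are symmetric. We may thus assume that the
family is separated.

Next we label the components. Let $n$ be their number. A \emph{labeling}
gives each horizontal component a label from $\{1,\dots,n\}$, each left
component of type $(a,c)$ a label from a set of size $nh_{ac}$, and each
right component of type $(b,d)$ a label from a set of size $nh'_{bd}$.
Distinct components of the same type must receive distinct labels, and we
regard the type as part of the label. Take one copy of the family for each
labeling. A \emph{corner} is a pair consisting of a vertical and a
horizontal label whose types have a common vertex, so that they could be
the two labels of a line. By (B2) and symmetry, every corner is occupied by
the same number $m$ of lines, namely the number of labelings divided by
$n^2$. Since the family is separated, a corner is occupied at most once in
each copy.

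We reduce $m$ to one by a variant of a device of Wilson \cite{W}. Number
the $m$ lines $\ell$ at each corner by $\iota(\ell)\in\Z/m$. Let
$\mathcal U$ be the set of horizontal labels and put
$Z=(\Z/m)^{\mathcal U}$. For a vertical component $v$ of a copy, define
$\theta_v\in Z$ as follows. Its coordinate at $x\in\mathcal U$ is
$\iota(\ell)$ if $v$ contains a line $\ell$ with horizontal label $x$, and
is zero otherwise. Replace each copy by $|Z|$ copies, indexed by $z\in Z$.
In the copy $z$, append $z_x$ to the label of the horizontal component
labeled $x$, and append $z+\theta_v$ to the label of $v$. Consider a new
corner, obtained from an old one with horizontal label $x$ by appending
$\zeta\in Z$ and $t\in\Z/m$. A line $\ell$ at the old corner occupies it, in
the copy $z$, exactly when $z=\zeta-\theta_v$ and
$\iota(\ell)=\zeta_x-t$. So every new corner is occupied exactly once.

The top labels and the bottom labels can each be identified with the edges
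of $nmY$. Let $H_{ac}$ and $H'_{bd}$ have the vertical labels as
orthonormal bases. Their dimensions are a common multiple of $h_{ac}$ and
$h'_{bd}$. Define a matrix coefficient of $u_{ef}$ to be the value of the
entry with the four given labels, and to be zero if there is no such entry.
There is at most one, since the labels determine its row and column. The
matrices in (C1) and (C2) are direct sums of panels of the first and second
kinds. So $u$ is a connection, and by (B3) the operators \eqref{eq:uniform}
are nonzero.

Finally, let a finite group act unitarily and irreducibly on each of the
spaces $H_{ac}$ and $H'_{bd}$, for instance a product of Heisenberg groups.
The edge sum of the connections $(gu_{ef}g^{-1})$, over all group elements
$g$, is uniform by Schur's lemma.
\end{proof}

\section{Removing the divisibility condition}\label{sec:div}

The next lemma is a Kochen--Specker theorem modulo $j$. It is closely
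related to the theorem of Harding, Jager and Smith on group-valued measures
\cite{HJS}, and for $j=2$ such configurations are the quantum perfect
matchings of \cite{CMNR}. We include a short proof, which uses a special
case of the Ramsey property of simplices on spheres (compare \cite{MR}). An
orthonormal basis is regarded as a set of rank-one projections.

\begin{lemma}\label{lem:KS}
For every $j\ge2$ there are integers $q$ and $k\equiv1\pmod j$, and
orthonormal bases $\beta_1,\dots,\beta_k$ of $\R^q$, such that each
projection belongs to $\beta_x$ for a number of indices $x$ divisible by
$j$.
\end{lemma}

\begin{proof}
Let $q$ be a large multiple of $j$. Suppose that $m$ is a function from the
lines of $\R^q$ to $\Z/j$ whose sum over every orthonormal basis is $w$. We
claim that $w=0$. The sum of $m$ over an orthonormal basis of a subspace
$D$ depends only on $D$, and we denote it by $m(D)$.

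The trigonometric polynomial $2j-1-2\sum_{l=1}^{j-1}\cos l\theta$ is
positive. By the Fej\'er--Riesz theorem there are real numbers
$c_1,\dots,c_j$ with $\sum_tc_t^2=2j-1$ and $\sum_tc_tc_{t+l}=-1$ for
$1\le l<j$. Let $\xi,\xi',\varepsilon_1,\dots,\varepsilon_{q-2}$ be any
orthonormal basis. For $I=\{i_1<\dots<i_j\}$ put
$v_I=\sum_tc_t\varepsilon_{i_t}$, and color $I$ by the four values
$m(\xi\pm v_I)$, $m(\xi'\pm v_I)$. If $q$ is large in terms of $j$, Ramsey's
theorem gives a homogeneous set of size $2j-1$. Let $v_1,\dots,v_j$ be the
vectors attached to its intervals of length $j$. Their pairwise inner
products are $-1$, and their mean $v$ is a unit vector.

The vectors $\xi+v_1,\dots,\xi+v_j$ are orthogonal and have the same value
of $m$, so $m$ vanishes on their span. That span is the orthogonal sum of
$\R(\xi+v)$ and $D=\operatorname{span}\{v_p-v_{p'}\}$. Hence
$m(\xi+v)=-m(D)$. The same holds for $\xi-v$ and for $\xi'\pm v$. Therefore
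\[
 m(\xi)+m(v)=m(\xi+v)+m(\xi-v)=m(\xi'+v)+m(\xi'-v)=m(\xi')+m(v).
\]
Thus $m$ is constant on each orthonormal basis, and $w=q\,m(\xi)=0$.

Now view the bases as elements of the free $\Z/j$-module on the lines. The
sums $\sum n_\beta$, taken over the relations $\sum n_\beta\beta=0$, form
an ideal of $\Z/j$. If it were proper, some $w\ne0$ would annihilate it,
and $\beta\mapsto w$ would define a homomorphism on the span of the bases.
As $\Z/j$ is self-injective, this homomorphism would extend to the free
module, contradicting the claim. So there is a relation with
$\sum n_\beta=1$. Repeat each $\beta$ a number of times congruent to
$n_\beta$.
\end{proof}

We call a connection on $X$ \emph{mixing} if it is an edge sum of three
connections, two of which are uniform connections on graphs with the same
support as $X$. We write $E^0$ and $E^1$ for the edge sets of these two
summands.

\begin{proposition}\label{prop:multiples}
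Let $Y_1,\dots,Y_r$ be connected graphs with the same even vertex set and
Perron vector $\mu$. There are an integer $k_0$ and positive integer
matrices $h,h'_1,\dots,h'_r$ such that $kY_t$ has a mixing connection of
dimension $(h,h'_t)$ for all $t$ and all $k\ge k_0$. We may take
$h'_t=h'_{t'}$ whenever $Y_t$ and $Y_{t'}$ have the same odd vertex set and
the same Perron vectors.
\end{proposition}

\begin{proof}
Normalize the odd Perron vectors by $\|\nu_t\|=\|\mu\|$, and apply
Lemma~\ref{lem:balanced} to each $Y_t$. Keep the panels fixed, and regard
their weights and the parameters as unknowns, with $h$ common to all $t$
and with the required identifications among the $h'_t$. Conditions (B1) and
(B2) form a homogeneous linear system with integer coefficients. It has a
positive real solution, hence a positive integer solution. By
Lemma~\ref{lem:assemble}, each graph $Y=Y_t$ has a multiple $jY$, $j\ge2$,
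with a uniform connection $u$ whose dimension is a multiple of $(h,h'_t)$.

Take the bases of Lemma~\ref{lem:KS} for this $j$. For each projection $P$,
partition $\{x:P\in\beta_x\}$ into sets $S$ of size $j$. Identify the edges
of $kY$ with the pairs $(e,x)$, $1\le x\le k$. Let $u^S$ be a copy of $u$
on the edges with $x\in S$, extended by zero, and put
\[
 \tilde u=\sum_{(P,S)}u^S\otimes P .
\]
If two distinct pairs $(P,S)$ and $(P',S')$ have $x\in S\cap S'$, then $P$
and $P'$ are distinct members of $\beta_x$, hence orthogonal. So the
projections $1_S\otimes P$ are orthogonal, and their sum is the identity.
In each of the matrices (C1) and (C2), the term $u^S\otimes P$ is the
required multiple of a partial isometry with initial and final projection
$1_S\otimes P$. Thus $\tilde u$ is a connection on $kY$.

After amplification, all the connections constructed have dimension
$(\kappa h,\kappa h'_t)$ with one common $\kappa$. Since $j$ and $k$ are
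coprime, every large integer has the form $(2+n)j+n'k$ with $n,n'\ge0$. The
corresponding edge sum is mixing.
\end{proof}

We shall use the following standard fact twice.

\begin{lemma}\label{lem:cone}
Let $\Lambda$ be a lattice in a real vector space, and let $\mathcal C$ be a
closed cone whose nonzero points lie in an open convex cone $\mathcal C'$.
There is a finite set $T\subset\Lambda\cap\mathcal C'$ such that, for every
$k_0$, all but finitely many points of $\Lambda\cap\mathcal C$ have the form
$\sum_{t\in T}k_tt$ with integers $k_t\ge k_0$.
\end{lemma}

\begin{proof}
By compactness, choose $T$ so that the cone it generates contains
$\mathcal C\setminus\{0\}$ in its interior. After adjoining a lattice point
deep in $\mathcal C'$ and its translates by a basis, we may assume that $T$
generates $\Lambda$. The finitely many lattice points in $\sum_t[0,1]t$ are
then integer combinations of $T$, with coefficients at least $-k_1$, say.
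If $x\in\Lambda\cap\mathcal C$ is large, then $x-(k_0+k_1)\sum_tt$ is a
nonnegative real combination of $T$. Take the integer parts of its
coefficients.
\end{proof}

\begin{proposition}\label{prop:cones}
Fix a positive vector $\mu$ on $V$, finitely many positive vectors $\nu_s$
on finite sets $V'_s$, and $\rho>1$. There are a matrix $h$ and an integer
$k_1\ge10$ with the following property. Suppose a graph has Perron vectors
$(\mu,\nu_s)$ for some $s$, all its multiplicities are at least $k_1$, and
their ratios are at most $\rho$. Then it has a mixing connection of left
dimension $h$.
\end{proposition}

\begin{proof}
The integer matrices $X$ with $X\nu_s\in\R\mu$ and $X\tp\mu\in\R\nu_s$ form
a lattice in their real span. Apply Lemma~\ref{lem:cone}, with
$\mathcal C'$ the cone of positive matrices in this span and $\mathcal C$
the cone defined by the bound $\rho$. This gives a finite set $T_s$ of
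graphs with positive entries. Apply Proposition~\ref{prop:multiples} to the
union of the $T_s$, and take edge sums.
\end{proof}

\section{The higher relative commutants}\label{sec:comm}

\begin{proposition}\label{prop:TL}
Let $X=(X_1|\cdots|X_m)$, where the blocks $X_r$ have the same Perron vector
$\mu$ on $V$ and all multiplicities are at least $10$. Suppose each $X_r$
has a mixing connection of left dimension $h$. Suppose also that the pairs
$\{r,r'\}$ for which $(X_r|X_{r'})$ has a mixing connection of left
dimension $h$ form a connected graph on $\{1,\dots,m\}$. Then
$\|X\|^2\in\mathcal I$.
\end{proposition}

We need the following consequence of Chirvasitu's theorem that $U_k^+$ is
topologically generated by $U_k$ and the dual of the free group
\cite[Theorem~3.1]{Ch}, together with Banica's description of the invariants
of $U_k^+$ \cite{Ban}. Let $k\ge2$, and consider a tensor in a product of
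copies of $\C^k$ and its conjugate. Read each standard basis tensor as a
word in $k$ free generators and their inverses. \emph{If the tensor is
$U_k$-invariant and is supported on words which are trivial in the free
group, then it is a linear combination of noncrossing pairings which join
copies of $\C^k$ to conjugate copies.}

\begin{proof}
Call a connection \emph{local} if $H_{aa}=H'_{bb}=\mathcal K$, the other
spaces are zero, and $u_{ef}=\sqrt{\mu_a\nu_b}\,v_{ef}$ with $v_{ef}=0$
unless $e$ and $f$ are parallel. Let $(g_e)$ be finite-dimensional unitaries
which freely generate a free group, one for each edge. We take the direct
sum of the following connections on $X$.
\begin{enumerate}
\item[(a)] The identity connection, $v_{ef}=\delta_{ef}$.
\item[(b)] For each $(a,b)$, the local connections given by finitely many
unitaries generating a dense subgroup of $U(\C^{E_{ab}})$, and the one
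given by $v_{ef}=\delta_{ef}g_e$ on $E_{ab}$. These are the identity on all
other edges.
\item[(c)] The local connection $v_{ef}=\delta_{ef}g_e$ on all edges.
\item[(d)] The concatenation of the mixing connections on the blocks. Also,
for each pair $\{r,r'\}$ in the hypothesis, the concatenation of the mixing
connection on $(X_r|X_{r'})$ with those on the other blocks.
\end{enumerate}
The vertical graphs are connected by (d). We obtain a commuting square
subfactor $N\subset M$ of index $\|X\|^2>4$.

By Ocneanu compactness \cite[Theorem~5.7.6]{JS},
$N'\cap M_{n-1}=A_{1,0}'\cap A_{0,n}$. Let $x$ belong to this algebra. Since
$x$ commutes with $A_{0,0}$, it is a matrix indexed by pairs of paths of
length $n$ with the same endpoints. We regard it as a function on loops
$\gamma=(e_1,\dots,e_{2n})$ based at even vertices. In the path model, the
inclusion $A_{0,n}\subset A_{1,n}$ sends $x$ to $W(x\otimes1)W^*$, where $W$
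is the product of $n$ alternately reflected copies of the connection. The
commutant of $A_{1,0}$ consists of the operators $1\otimes y$. So
$W(x\otimes1)W^*=1\otimes y$, and the summand (a) shows that $y=x$.
Consequently, for each summand $u$, each $a$, and each loop
$\phi=(f_1,\dots,f_{2n})$ based at a vertex $c$,
\begin{equation}\label{eq:flat}
 \sum_{\gamma\text{ based at }a}\kappa(\gamma,\phi)\,x(\gamma)\,
 u_{e_1f_1}u_{e_2f_2}^*\cdots u_{e_{2n-1}f_{2n-1}}u_{e_{2n}f_{2n}}^*
 =x(\phi)\,1_{H_{ac}} .
\end{equation}
Here $\kappa(\gamma,\phi)>0$ is a product of Perron--Frobenius factors, and
depends only on the vertices of the two loops. For a local connection it
cancels the factors $\sqrt{\mu_a\nu_b}$.

A \emph{pairing} $\pi$ will be a partition of the legs $1,\dots,2n$ into
arcs $\{i<j\}$, each joining an odd and an even leg. Put
$\area(\pi)=\sum(j-i)$. Give both legs of an arc the \emph{color}
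$i\bmod2$. Two legs of opposite parity and equal color consist of a first
leg and a second leg of $\pi$. Hence:
\begin{equation}\label{eq:area}
\parbox{0.82\textwidth}{if a pairing $\pi'$ joins only legs of equal
$\pi$-color, then $\area(\pi')\ge\area(\pi)$, with equality only if $\pi$
and $\pi'$ have the same first legs.}
\end{equation}
Let $\chi_\pi$ be the indicator of the loops in which joined legs carry the
same edge.

We first restrict $x$ to the loops with a fixed vertex sequence. Each leg
then belongs to a fixed bundle $E_{ab}$. Apply \eqref{eq:flat} to the
summands (b), and use the result quoted above in each bundle. It gives
$x=\sum c_\pi\chi_\pi$, where $\pi$ joins legs in the same bundle and arcs
in the same bundle do not cross. Such a pairing is determined by its first
legs. We claim that $c_\pi=0$ whenever $\pi$ has a crossing.

Let $x'$ be the part of the sum over pairings with a crossing. By (c), $x$
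is supported on loops whose word $g_{e_1}g_{e_2}^{-1}\cdots$ is trivial.
This is also true of $\chi_\pi$ for noncrossing $\pi$, hence of $x'$.
Suppose that some $\pi$ with a crossing has $c_\pi\ne0$, and choose one of
largest area. Repeatedly delete arcs whose legs are consecutive among the
remaining legs. A nonempty set of arcs survives. Each surviving arc has at
most four neighbors, where two arcs are neighbors if they have consecutive
surviving legs. So we can give all arcs one of five shades in such a way
that neighbors have different shades.

In each bundle fix ten edges, indexed by a color and a shade, and put the
corresponding edge on both legs of each arc. The word of the resulting loop
$\gamma$ reduces to the word on the surviving legs, which is nonempty and
reduced. Thus $x'(\gamma)=0$. But \eqref{eq:area} and the choice of $\pi$
give $x'(\gamma)=c_\pi$. This proves the claim.

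For noncrossing $\pi$, the vertex sequence of a loop with $\chi_\pi=1$ is
the same as a labeling $\ell$ of the regions of $\pi$, by even and odd
vertices alternately. The Temperley--Lieb diagram
$\Theta_\pi\in N'\cap M_{n-1}$ is $\chi_\pi$ times a positive function of
$\ell$. We have therefore shown that
\[
 x=\sum_{\pi\text{ noncrossing}}F_\pi\,\Theta_\pi ,
\]
where each $F_\pi$ is a function of the labeling. Suppose $x$ is not in the
Temperley--Lieb algebra. After subtracting diagrams, we may assume that each
$F_\pi$ is zero or nonconstant. Choose $\pi$ of largest area with
$F_\pi\ne0$.

Take a summand in (d), and let $E^0,E^1$ be the unions of the distinguished
edge sets of its mixing pieces. Fix a labeling $\ell'$. Sum \eqref{eq:flat}
over the loops $\phi$ with $\chi_\pi(\phi)=1$ and labeling $\ell'$ in which
each leg of color $i$ carries an edge of $E^i$. Only loops $\gamma$ with the
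same restriction on their edges contribute. On all such loops
$x=F_\pi\Theta_\pi$, by \eqref{eq:area}. Now sum over the edges one arc at a
time, starting with the innermost arcs. Each step gives one of the scalars
\eqref{eq:uniform} for a uniform summand, or gives zero if the two odd
vertices belong to different pieces of the concatenation. Summing also over
$a$, we obtain
\[
 \sum_\ell P(\ell,\ell')F_\pi(\ell)=Q(\ell')F_\pi(\ell'),
\]
where $P\ge0$ and $Q>0$ do not depend on $x$. Moreover $P(\ell,\ell')>0$
exactly when $\ell$ and $\ell'$ label each odd region by vertices in the
same piece. This is an equivalence relation. The same calculation for
$\Theta_\pi$ in place of $x$ gives $\sum_\ell P(\ell,\ell')=Q(\ell')$. By
the maximum principle, applied to real and imaginary parts, $F_\pi$ is
constant on each equivalence class.

The first summand in (d) now shows that $F_\pi$ depends only on the blocks
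containing the labels of the odd regions. All labelings are possible, as
$X$ has positive entries. The summand for $\{r,r'\}$ shows that $F_\pi$ does
not change when the block at one region is switched between $r$ and $r'$.
These pairs form a connected graph, so $F_\pi$ is constant. This is a
contradiction.
\end{proof}

\section{Graphs of prescribed norm}\label{sec:norm}

Let $K$ have degree $n$ and embeddings
$\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_n$. Through these we regard
$\OK$ as a lattice in $\R^n$. The realization of totally real integers as
eigenvalues of graphs goes back to Estes (see \cite{BEG}). We need them to
be Perron eigenvalues, with Perron vectors from a fixed finite list.

We use the following identity. Suppose $A^+A=I$, $B^+B=I$ and
$A\tp Z=(Z')\tp B$. Then
\begin{equation}\label{eq:solve}
 S=ZB^++(Z'A^+)\tp-(A^+)\tp A\tp ZB^+
 \quad\text{satisfies}\quad SB=Z,\quad S\tp A=Z'.
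\end{equation}

\begin{lemma}\label{lem:graphs}
Let $T$ be a finite set of totally positive elements of $\OK$, and let
$0<\varepsilon<1$. There are positive vectors $\mu$ and $\nu_t$, $t\in T$,
and a constant $\rho>1$, with the following property. If $t\in T$,
$\alpha\in\OK$, $\alpha\ge\rho$, and
$\sigma_l(t\alpha^2)\le(1-\varepsilon)t\alpha^2$ for $l\ge2$, then there is
an integer matrix $X$ with entries in $[\alpha/\rho,\rho\alpha]$ such that
\begin{equation}\label{eq:X}
 X\nu_t=t\alpha\,\mu,\qquad X\tp\mu=\alpha\,\nu_t .
\end{equation}
In particular $\|X\|^2=t\alpha^2$.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_n$ be a basis of $\OK$ and put $\omega_0=0$. Let
\[
 F=\{1\}\times\{0,\pm\sqrt{3/2}\}^{n-1},\qquad U=F\times\{0,\dots,n\},
\]
and let $\Phi$ be the $U\times n$ matrix whose row $(x,i)$ is $x$. Then
$\Phi\tp\Phi=|U|I$, and the products $x_lx_{l'}$, $l\le l'$, are linearly
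independent functions on $F$.

Let $R$ be a large integer. For $t\in T\cup\{1\}$ and $x\in F$, choose
$m^t_x\in\OK$ nearest to the point $(R\sqrt{\sigma_lt}\,x_l)_l$, and put
$m^t_{(x,i)}=m^t_x+\omega_i$. The matrices
\[
 \Phi_t=\Bigl(\frac{\sigma_l(m^t_u)}{R\sqrt{\sigma_lt}}\Bigr)_{u,l}
\]
tend to $\Phi$ as $R\to\infty$. By the linear independence just noted, there
are diagonal matrices $P_t=\operatorname{diag}(p^t_u)$ tending to $I$ with
$\Phi_t\tp P_t\Phi_t=|U|I$. This equation says that
\[
 \sum_up^t_u\Tr(ym^t_u)\Tr(zm^t_u)=|U|R^2\Tr(tyz)\qquad(y,z\in K).
\]
It is a rational linear system, so we may take the $p^t_u$ rational.

Given $t$ and $\alpha$ as in the statement, let $D$ be the diagonal matrix
with entries $D_l=\sigma_l(\alpha)\sqrt{\sigma_lt}$. Then
$|D_l|\le(1-\varepsilon/2)D_1$ for $l\ge2$. Define a symmetric stochastic
matrix $\Pi$ on $U$ as follows. With probability $\varepsilon/2$, move to a
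uniformly random point. Otherwise, multiply the coordinates $x_l$,
$l\ge2$, by independent random signs with means
$D_l/((1-\varepsilon/2)D_1)$. The matrix $C_0=D_1\Pi$ has entries at least
$\varepsilon D_1/(2|U|)$, and $C_0\Phi=\Phi D$. Apply \eqref{eq:solve} to
$A=\Phi_1$ and $B=\Phi_t$, with their Moore--Penrose inverses, and to
\[
 Z=P_1\Phi_1D-C_0\Phi_t,\qquad Z'=P_t\Phi_tD-C_0\Phi_1 .
\]
Both $A\tp Z$ and $(Z')\tp B$ equal $|U|D-\Phi_1\tp C_0\Phi_t$. We obtain a
matrix $C=C_0+S$ with
\begin{equation}\label{eq:C}
 C\Phi_t=P_1\Phi_1D,\qquad C\tp\Phi_1=P_t\Phi_tD .
\end{equation}
As $R\to\infty$, $S/D_1$ tends to zero uniformly in $t$ and $\alpha$. Fix
$R$ so large that all $p^t_u$ and $m^t_u$ are positive and the entries of
$C$ are always between $\varepsilon D_1/(4|U|)$ and $2D_1$.

Let $q$ be a common denominator of the $p^t_u$. Let $\nu_t$ be the vector in
which each $m^t_u$ is repeated $qp^t_u$ times, and let $\mu$ be the vector
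so obtained for $t=1$. Let $X_0$ be the real matrix whose entry at a copy of
$u$ and a copy of $u'$ is $C_{uu'}/(qp^1_up^t_{u'})$. Its entries lie
between two fixed positive multiples of $\alpha$. By \eqref{eq:C} it
satisfies \eqref{eq:X} under every embedding of $K$.

It remains to round $X_0$. Write $\mu=A\omega$, $\nu_t=B\omega$,
$t\alpha\mu=Z\omega$ and $\alpha\nu_t=Z'\omega$, now with integer matrices
$A,B,Z,Z'$ and $\omega=(\omega_1,\dots,\omega_n)\tp$. Then $X_0B=Z$ and
$X_0\tp A=Z'$, which implies $A\tp Z=(Z')\tp B$. The entries of $\mu$
generate $\OK$ as a group, and so do those of $\nu_t$. Hence $A$ and $B$
have integer left inverses, and \eqref{eq:solve} gives an integer solution
of $XB=Z$, $X\tp A=Z'$. The homogeneous system is rational and does not
depend on $\alpha$. So there is an integer solution within a bounded
distance of $X_0$, and it has the required size if $\rho$ is large enough.
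\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Dirichlet's unit theorem there is a compact set $Q\subset(0,\infty)^n$
such that every totally positive $\lambda\in\OK$ can be written as
\[
 \lambda=\eta^2\lambda',\qquad \eta>0\text{ a unit},\qquad
 \lambda'\in\OK\cap\R_{>0}Q .
\]
Cover $Q$ by finitely many closed cones $\mathcal C$. We choose them so
narrow that the nonzero points of each lie in an open convex cone
$\mathcal C'\subset(0,\infty)^n$ in which
\[
 x_l/x_1\le(1+\varepsilon/2)\,y_l/y_1\qquad(x,y\in\mathcal C',\ 2\le l\le n).
\]
It suffices to treat those $\lambda$ in the theorem for which $\lambda'$
lies in one such $\mathcal C$. Let $T\subset\OK\cap\mathcal C'$ be given by
Lemma~\ref{lem:cone}. For $t\in T$ and $l\ge2$ we have
\[
 \sigma_l(t\eta^2)\le(1+\varepsilon/2)(1-\varepsilon)\,t\eta^2
 \le(1-\varepsilon/2)\,t\eta^2 .
\]
In particular $t\eta^2$ is admissible, so $t\eta^2\ge1$.

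Apply Lemma~\ref{lem:graphs} to $T$ and $\varepsilon/2$, obtaining $\mu$,
$\nu_t$ and $\rho$. Then apply Proposition~\ref{prop:cones} with the ratio
bound $2\rho^2$ to the vectors $\nu_t$ and the juxtaposed vectors
$(2\nu_t,3\nu_{t'})$, for $t,t'\in T$. This gives $h$ and $k_1$. Choose
$s\ge1$ with $2^s\ge\rho k_1\sqrt t$ for all $t\in T$, and put
\[
 m_i=2^{s-i}3^i\qquad(0\le i\le s).
\]
None of these choices depends on $\lambda$.

Since $m_i\eta\ge\rho k_1$, Lemma~\ref{lem:graphs} with $\alpha=m_i\eta$
gives graphs $X_{t,i}$ with all multiplicities at least $k_1$ and
\[
 X_{t,i}X_{t,i}\tp\mu=t\,m_i^2\eta^2\mu .
\]
The graph $X_{t,i}$ has Perron vectors $(\mu,\nu_t)$. Because
$m_{i+1}/m_i=3/2$, the graph $(X_{t,i}|X_{t',i+1})$ has Perron vectors $\mu$
and $(2\nu_t,3\nu_{t'})$, and the ratios of its entries are at most
$2\rho^2$. All these graphs therefore have mixing connections of left
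dimension $h$.

The numbers $m_i^2$ have no common divisor, so every large integer is a
combination of them with positive integer coefficients. By the choice of
$T$, all $\lambda'\in\OK\cap\mathcal C$ outside a finite set $T_0$ thus have
the form
\[
 \lambda'=\sum_{t\in T}\sum_{i=0}^sn_{t,i}\,m_i^2\,t,\qquad n_{t,i}\ge1 .
\]
Let $X$ be the juxtaposition of $n_{t,i}$ copies of each $X_{t,i}$. Then
$XX\tp\mu=\lambda\mu$, so $\|X\|^2=\lambda$. The pairs of blocks at
consecutive levels $i$, $i+1$ form a connected graph.
Proposition~\ref{prop:TL} gives $\lambda\in\mathcal I$.

It remains to treat $\lambda=t\eta^2$ with $t$ in the finite set $T_0$, from
which we discard zero. Apply Lemma~\ref{lem:graphs} to $T_0$ and
$\varepsilon$, and then Proposition~\ref{prop:cones} to the resulting
vectors. If $\lambda$ is large, so is $\eta$, and the choice $\alpha=\eta$
gives a graph of squared norm $\lambda$ with a mixing connection.
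Proposition~\ref{prop:TL} applies with one block. Finally, $\OK$ contains
only finitely many admissible numbers below any given bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
The admissible $\lambda\le x$ in $\OK$ are the lattice points in the region
$0<\lambda_l\le\lambda_1\le x$. The part of this region where
$\lambda_l\le(1-\varepsilon)\lambda_1$ for all $l\ge2$ has relative volume
$(1-\varepsilon)^{n-1}$. Letting $x\to\infty$ and then $\varepsilon\to0$
proves (i). For (ii), a totally positive Pisot number $\lambda\ge2$ which
generates $K$ satisfies the hypothesis of Theorem~\ref{th:main} with
$\varepsilon=1/2$. For (iii), take $K=\Q(\lambda)$. Then $\lambda$ satisfies
the hypothesis for some $\varepsilon$, and its multiples and powers satisfy
it for the same $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:traces}]
By the unit theorem, $K$ contains a unit $\theta>1$ whose other images have
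absolute value less than one. The numbers $\lambda=b\theta^{2m}$ generate
$K$, and they lie in $\mathcal I$ for large $m$ by Theorem~\ref{th:main}.
The nonleading coefficients of the minimal polynomial of $\lambda$ are
divisible by $b$, and the constant coefficient is $\pm b^n$. Their gcd
therefore has the same prime divisors as $b$. Now apply
\cite[Lemma~3.1 and Theorem~3.2]{BN}.
\end{proof}

\end{document}
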